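\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\f}{\mathfrak f}
\newcommand{\pol}{\operatorname{pol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Logarithmic families of Lagrangian cycles and the arithmetic support of holonomic $\D$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Reduction modulo $p$ attaches to a holonomic $\D$-module a Lagrangian cycle, which in general changes with $p$. On the affine line, Kontsevich placed these cycles in one ``logarithmic family'' defined in characteristic zero, and he predicted the same picture in every dimension. We construct these families on any smooth affine variety and prove the prediction. We then use them to disprove his accompanying conjecture that every smooth closed Lagrangian belongs to a smooth logarithmic family.
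\end{abstract}

\section{Introduction}
\subsection{A short history}
Let $k$ be an algebraically closed field of characteristic zero, $X$ a smooth connected affine variety of dimension $n\geq1$ over $k$, and $\omega$ the symplectic form of $T^*X$. A \emph{Lagrangian cycle} is a finite sum, with positive integer coefficients, of closed irreducible Lagrangian subvarieties.

A holonomic $\D_X$-module $M$ has a model over a finitely generated ring $R\subset k$. Each homomorphism $\varphi:R\to\overline{\mathbb F}_p$ gives a module $M_\varphi$ over the crystalline differential operators of $X_\varphi$. The center of this algebra is the ring of functions on the Frobenius twist of $T^*X_\varphi$. For the Weyl algebra it is generated by the $x_i^p$ and the $\partial_i^p$. The support of $M_\varphi$ over the center, counted with multiplicities and divided by $p^n$, is the Frobenius twist of a unique cycle $C_\varphi(M)$ on $T^*X_\varphi$. Kontsevich \cite{Ko} calls the collection of these supports the \emph{arithmetic support} of $M$.

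For $X=\A^1$, he expands the branches at infinity of a plane curve in Puiseux series and truncates them modulo $O(1/x)$. The curves with given truncations form a \emph{logarithmic family}, and the arithmetic support of a cyclic module belongs to one such family \cite[\S3.4]{Ko}. In \cite[\S4.1]{Ko} he makes two predictions.
\begin{itemize}
\item[(A)] Logarithmic families of Lagrangian cycles can be defined when $n>1$, and the arithmetic support always belongs to one of them.
\item[(B)] (Conjecture 3 of \cite{Ko}.) Every smooth closed Lagrangian is a fiber of a smooth logarithmic family, which is locally unique.
\end{itemize}
In (B), a \emph{smooth logarithmic family} is a closed subvariety $\mathcal L\subset T^*X\times S$, smooth over a smooth base $S$, with Lagrangian fibers, such that for every $s$ the natural map $T_sS\to\Gamma(\mathcal L_s,\Omega^1)$ identifies $T_sS$ with the space $\Omega_{\log}(\mathcal L_s)$ of $1$-forms with logarithmic singularities at infinity.

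The first two conjectures of \cite{Ko}, in the holonomic case, were proved by Bitoun \cite{Bi}: for $R$ large enough, all the $C_\varphi(M)$ are Lagrangian and their degree is bounded. Other proofs that they are Lagrangian were given by Van den Bergh \cite{VdB} and Etingof \cite{Et}. Mochizuki \cite[\S2.2.3]{Mo} relates the irregular values of a connection in one variable to the eigenvalues of its $p$-curvature. Modules with a prescribed constant support are studied by Dodd \cite{Do} and by Kanel-Belov and Fedorov \cite{KF}.\footnote{An appendix of \cite{KF} concerns two further conjectures of Kontsevich. We have not checked whether it overlaps with our Theorem \ref{th3}.} For deformations of complex Lagrangians see also \cite[\S8]{KS}. To our knowledge, (A) has remained open.

\subsection{Main results}
Let $K\supset k$ be algebraically closed, $L$ an irreducible Lagrangian subvariety of $T^*X_K$, and $\delta$ a $k$-derivation of $K$. Extend $\delta$ to $K(L)$ and contract it with $\omega$. This gives a rational $1$-form on $L$, which in local coordinates is
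\begin{equation}\label{vel}
\eta_\delta=\sum_i(\delta\xi_i\,dx_i-\delta x_i\,d\xi_i).
\end{equation}
It does not depend on the extension, because $L$ is Lagrangian. We call it a \emph{velocity} of $L$, and of any cycle having $L$ as a component. A constructible set $\mathcal S$ of Lagrangian cycles of bounded degree is a \emph{logarithmic family} if all the velocities of all the members of $\mathcal S(K)$, for all $K$, are logarithmic forms. Geometrically, at a general point of any subvariety of $\mathcal S$, the tangent vectors to this subvariety give logarithmic forms.

We next generalize the truncated Puiseux series. A closed embedding $j:X\to\A^N$ transforms a Lagrangian cycle $C$ into a Lagrangian cycle $j_*C$ on $T^*\A^N=\A^{2N}$, namely its inverse image under $T^*\A^N|_X\to T^*X$. A \emph{frame} $\f$ consists of such an embedding and of linear symplectic coordinates $(x,\xi)$ on $\A^{2N}$, both defined over $k$. It is \emph{adapted} to $C$ if the closure of $j_*C$ in $\PP^{2N}$ has no point at infinity with $x=0$.

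Put $y=(x_2/x_1,\dots,x_N/x_1)$ and introduce the algebraically closed field
\[
F_k=\bigcup_{e\geq1}\overline{k(y)}\,((x_1^{-1/e}))\supset k(x).
\]
In an adapted frame, the fiber of $j_*C$ over the generic point $x$ consists of $r=\deg j_*C$ vectors $\xi_1,\dots,\xi_r\in F_k^N$, counted with multiplicities. We call them the \emph{branches}. Keeping in each branch only the terms $c(y)x_1^\nu$ with $\nu>-1$, we get an unordered $r$-tuple $\pol_\f(C)$, the \emph{polar part}. Two cycles are in the same \emph{class} if they have the same polar part in every frame adapted to both. This is an equivalence relation (Lemma \ref{trace}), and it involves no choice.

\begin{theorem}[Logarithmic families]\label{th1}~
\begin{enumerate}
\item[(a)] Every class is an affine variety and is a logarithmic family.
\item[(b)] Every logarithmic family meets only finitely many classes.
\item[(c)] The connected components of the classes depend only on the symplectic variety $(T^*X,\omega)$.
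\end{enumerate}
\end{theorem}

Cycles of bounded degree are parametrized by Chow varieties, which are defined over $R$. So a constructible set $\B$ of cycles has a model once $R$ is large enough, and hence reductions $\B_\varphi$. By Chevalley's theorem, any finite number of inclusions between such sets remain true in all the reductions after enlarging $R$. In particular the choice of the model is immaterial. The next theorem proves (A).

\begin{theorem}[Arithmetic support]\label{th2}
For every holonomic $\D_X$-module $M$ there is a unique class $\B(M)$ such that, for $R$ large enough,
\[
C_\varphi(M)\in\B(M)_\varphi\quad\text{for all primes $p$ and all }\varphi:R\to\overline{\mathbb F}_p .
\]
In any adapted frame, the polar part of $\B(M)$ consists of the gradients of the irregular values of $j_+M$ along the hyperplane at infinity of the $x$-space.
\end{theorem}

The irregular values are recalled in Lemma \ref{LT}.

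\begin{corollary}
Two holonomic modules have their arithmetic supports in the same class if and only if they have the same irregular values, with multiplicities, in every frame adapted to both classes.
\end{corollary}

Singular members cannot be left out of this picture, because the existence statement in (B) is false.

\begin{theorem}[Smooth families]\label{th3}
The smooth closed connected curve $x^6\xi^2=x-1$ in $T^*\A^1$ is not a fiber of any smooth logarithmic family.
\end{theorem}

\subsection{Examples}
For $X=\A^1$ the classes are the families of Kontsevich (Remark \ref{dim1}). The Weber operator $\partial^2-x^2-a$ gives
\[
C_\varphi(M)=\{\xi^2=x^2+c\},\qquad c^p=\varphi(a)^p-\varphi(a).
\]
The class consists of all the curves $\xi^2=x^2+c$. Its polar part is $(x,-x)$, and the velocity is $dx/2\xi$.

In any dimension, take $f\in\OO(X)$, units $g_i$, and $M=\OO_X\,e^f\prod g_i^{a_i}$. Then $C_\varphi(M)$ is the graph of
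\[
df+\sum_i c_i\,dg_i/g_i,\qquad c_i^p=\varphi(a_i)^p-\varphi(a_i).
\]
These graphs form a logarithmic family when the $c_i$ vary, whereas the graphs of $c\,df$ do not if $f$ is nonconstant. Direct images under closed embeddings give twisted conormal bundles, which do not dominate the base.

\subsection{Organization of the paper}
Section \ref{spolar} shows that prescribing a polar part amounts to linear equations. Section \ref{svel} relates polar parts to velocities. In Section \ref{sth1} we compare different frames and obtain Theorem \ref{th1}. Theorem \ref{th2} is proved in Section \ref{sth2}, by checking the linear equations on a determinant in characteristic $p$. Section \ref{ssmooth} contains the counterexample, and the last section lists what remains open.

\section{Polar parts}\label{spolar}
\subsection{The spectral polynomial}
Fix $j$. The points at infinity of $j_*C$ form a subset of $\PP^{2N-1}$ of dimension $N-1$, which we call the \emph{trace}. The group $Sp(2N)$ is transitive on $\PP^{2N-1}$, and $\Lambda=\{x=0\}\subset\PP^{2N-1}$ also has dimension $N-1$. Hence the adapted coordinates form a dense open subset of $Sp(2N)$. Since $k$-points are dense, finitely many cycles always have a common adapted frame with the given $j$, even if they are defined over $K$.

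In the Chow variety of effective $N$-cycles of degree $r$ in $\PP^{2N}$, let $U_\f$ be the set of those which miss $\Lambda$. It is open and affine, being defined by the non-vanishing of the Chow form at $\Lambda$. Its members have no component at infinity. The \emph{spectral polynomial}
\begin{equation}\label{defP}
P_C(x,u,\lambda)=\prod_{b=1}^r\bigl(\lambda-\langle\xi_b,u\rangle\bigr),\qquad u=(u_1,\dots,u_N),
\end{equation}
is a specialization of the normalized Chow form. It is therefore a polynomial of degree $r$ in $(x,\lambda)$, whose coefficients are regular functions on $U_\f$. This description is valid in any characteristic.

\begin{lemma}\label{trace}
The polar part in one adapted frame determines the trace. Consequently, two cycles in the same class have the same adapted frames, and being in the same class is an equivalence relation.
\end{lemma}
\begin{proof}
The part $P^{\rm top}$ of $P_C$ of degree $r$ in $(x,\lambda)$ is obtained from \eqref{defP} by keeping the terms of degree one in the branches. A point $(x:\xi)$ is in the trace if and only if $P^{\rm top}(x,u,\langle\xi,u\rangle)=0$ for all $u$. For the second assertion, use a common adapted frame for each $j$.
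\end{proof}

\subsection{Linear equations}
Let $F$ be a non-archimedean valued field and $\eps>0$. We give $F^N$ the maximum norm, and $F[u,\mu]$ the Gauss norm $\|\cdot\|$ with $\|u_i\|=1$ and $\|\mu\|=\eps$.

\begin{lemma}\label{roots}
Let $\xi_1,\dots,\xi_r,\sigma_1,\dots,\sigma_r\in F^N$ and $\rho_a=\prod_b\max(\eps,|\sigma_a-\sigma_b|)$. The following conditions are equivalent.
\begin{enumerate}
\item[(i)] After renumbering the $\xi_b$, we have $|\xi_a-\sigma_a|\leq\eps$ for all $a$.
\item[(ii)] For all $a$, we have $\bigl\|\prod_b(\mu+\langle\sigma_a-\xi_b,u\rangle)\bigr\|\leq\rho_a$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Gauss norm is multiplicative, so the norm in (ii) is $\rho'_a=\prod_b\max(\eps,|\sigma_a-\xi_b|)$. Hence (i) implies (ii).

For a closed ball $B$, put $d(B)=\#\{b:\sigma_b\in B\}-\#\{b:\xi_b\in B\}$. Then
\begin{equation}\label{int}
\log(\rho'_a/\rho_a)=\int_\eps^\infty d\bigl(B(\sigma_a,\tau)\bigr)\frac{d\tau}{\tau}.
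\end{equation}
The balls of radius $\tau$ partition our finite set of vectors, and this partition changes at finitely many radii only. If (i) fails, the radii $\tau\geq\eps$ at which $d$ is not identically zero form an interval $[\eps,\tau_0)$ with $\tau_0>\eps$. At each radius the values of $d$ add up to zero, so some ball of radius just below $\tau_0$ has $d>0$. A ball with $d>0$ contains a ball with $d>0$ of any smaller radius. We thus find nested balls with $d>0$ at all radii in $[\eps,\tau_0)$. The smallest contains some $\sigma_a$, and for this $a$ the integral \eqref{int} is positive.
\end{proof}

On $F_k$ we take $|g|=\exp(\deg g)$, where $\deg g$ is the highest exponent of $x_1$, and $\eps=|x_1|^{-1}$. Let $\sigma=(\sigma_1,\dots,\sigma_r)$ be a tuple of vectors in $F_k^N$ with only exponents $>-1$. By the lemma, $\pol_\f(C)=\sigma$ if and only if $\deg j_*C=r$ and
\begin{equation}\label{E}
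\bigl\|P_C(x,u,\langle\sigma_a,u\rangle+\mu)\bigr\|\leq\rho_a,\qquad a=1,\dots,r.
\end{equation}
These inequalities say that certain coefficients in $\overline{k(y)}$ vanish. Expanded in a basis of $\overline{k(y)}$ over $k$, they are linear equations for the coefficients of $P_C$. The same equations work over $K$, since $K$ and $\overline{k(y)}$ are linearly disjoint over $k$.

We write $\B_\f(\sigma)$ for the set of Lagrangian cycles on $T^*X$ to which $\f$ is adapted and whose polar part is $\sigma$.

\begin{lemma}\label{closed}
The map $C\mapsto j_*C$ identifies $\B_\f(\sigma)$ with a closed subset of $U_\f$.
\end{lemma}
\begin{proof}
Being Lagrangian is a constructible condition. It is stable under specialization along a curve. Indeed, after a finite base change and a normalization, the total space is smooth over the base at the generic points of the special fiber, and the relative form $\omega$ vanishes there.

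A Lagrangian cycle has the form $j_*C$ exactly when it lies in the coisotropic variety $T^*\A^N|_X$, because it is then a union of characteristic leaves. This is a closed condition, and so is \eqref{E}.
\end{proof}

\section{Velocities}\label{svel}
Let $v$ be a divisorial valuation of a function field in characteristic zero. \emph{Logarithmic coordinates} at $v$ are elements $z_1,\dots,z_d$ such that $v(z_1)>0$ and $z_2,\dots,z_d$ are units whose residues form a transcendence basis of the residue field. A form is \emph{logarithmic at $v$} if its coefficients in the $dz_i/z_i$, or in their exterior products, are $v$-integral. This does not depend on the coordinates. The form is \emph{logarithmic} if this holds at every $v$. For a regular form on a smooth variety, this is the usual condition on a normal crossing compactification.

The restriction of $v$ to a subfield containing the constants is trivial or divisorial. In the second case, logarithmic coordinates of the subfield can be completed to logarithmic coordinates at $v$. So a form is logarithmic at the restricted valuation if and only if its pull-back is logarithmic at $v$. In particular we may pass to finite extensions, and replace a component $L$ by $j_*L$, whose velocities are the pull-backs of those of $L$.

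We use Deligne's regularity criterion \cite[II.4.1]{De} for the connection $d+\eta$. An algebraic proof is given in \cite{An}.

\begin{theorem}[Deligne]\label{deligne}
A closed rational $1$-form $\eta$ on a normal projective variety is logarithmic as soon as it is logarithmic along every prime divisor of this variety.
\end{theorem}

\begin{proposition}\label{const}
Let $C$ be a Lagrangian cycle over $K$ and $\f$ an adapted frame. All the velocities of $C$ are logarithmic if and only if $\pol_\f(C)$ has its coefficients in $\overline{k(y)}$.
\end{proposition}
\begin{proof}
Extend $\delta$ to $\overline{K(y)}$ by $\delta y=0$, and then to $F_K$ coefficient by coefficient. Let $L$ be a component of $j_*C$. Since $\delta x=0$, we have $\eta_\delta=\langle\delta\xi,dx\rangle$. This form is closed, because $\langle\xi,dx\rangle$ is closed on $L$.

Let $Z$ be the normalization of $\PP^N_K$ in $K(L)$. Its divisors above the hyperplane at infinity correspond to the valuations given by the branches. The forms $dx_i/x_1$ are a basis of the logarithmic forms there. So $\eta_\delta$ is logarithmic along these divisors if and only if $\deg\delta\xi_a\leq-1$ for all branches of $L$, that is, if and only if $\delta$ kills their polar parts. The elements of $\overline{K(y)}$ killed by every $\delta$ are those of $\overline{k(y)}$. This proves necessity.

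The part of $Z$ above $\A^N$ is the normalization of $L$, because $L$ is finite over $\A^N$. On its smooth locus $\delta$ extends locally to a regular derivation, so \eqref{vel} shows that $\eta_\delta$ is regular there. It thus has no pole along the remaining prime divisors of $Z$, and Theorem \ref{deligne} gives sufficiency.
\end{proof}

\section{Proof of Theorem \ref{th1}}\label{sth1}
\subsection{One-parameter families}
We must exclude that a family converges in one frame while a part of it escapes to infinity in another. Let $T$ be a smooth connected curve, $C$ a Lagrangian cycle over $k(T)$, and $C_s$ its specialization in $T^*X$ at $s\in T$. We put $K=\overline{k(T)}$ and call the closure of $C$ in $T^*X\times T$ the total space.

\begin{proposition}\label{paths}
The following conditions are equivalent.
\begin{enumerate}
\item[(i)] For some $\f$ and $\sigma$, the map $s\mapsto C_s$ is a morphism $T\to\B_\f(\sigma)$.
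\item[(ii)] On each component of the total space, $\omega$ is logarithmic at every divisorial valuation which is non-negative on the local ring of some closed point of $T$.
\item[(iii)] Condition (i) holds, with a suitable $\sigma$, in every frame adapted to $C$.
\end{enumerate}
\end{proposition}
\begin{proof}
Clearly (iii) implies (i). By Section \ref{svel}, condition (ii) can be tested on $j_*C$ for any $j$.

\smallskip
\emph{(i) implies (ii).} Let $\mathbb F$ be the function field of a component of the total space of $j_*C$. Let $v$ be a divisorial valuation of $\mathbb F$ which is non-negative on $\OO=\OO_{T,s_0}$. The coefficients of $P_C$ lie in $\OO$. If $v$ is trivial on $k(x)$, then $x$ and $\xi$ are $v$-integral and we are done.

Otherwise, choose logarithmic coordinates $z_1,\dots,z_N$ for the restriction of $v$ to $k(x)$. Put $z'=(z_2,\dots,z_N)$ and embed $K(x)$ in the field of Puiseux series in $z_1$ over $\overline{K(z')}$. We normalize its absolute value so that it agrees with $|\cdot|_v$ on $k(x)$. Write the closed forms $\theta_a=\langle\xi_a,dx\rangle$ in the basis $dz_i/z_i$, and let $\tau_a$ be the part of $\theta_a$ with negative exponents of $z_1$.

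Each $\tau_a$ is closed, since $d$ respects these exponents. The velocities $\delta\theta_a$ are logarithmic by Proposition \ref{const}, so $\delta\tau_a=0$ for all $\delta$. Hence the $\tau_a$ are defined over a finite extension $\mathbb E$ of $k(x)$.

We apply Lemma \ref{roots} in the basis $dz_i/z_i$, with $\eps=1$. It bounds the coefficients of
\[
Q_a=\prod_b\bigl(\mu+\langle\tau_a-\theta_b,u\rangle\bigr)
\]
by $\rho_a=\prod_b\max(1,|\tau_a-\tau_b|)$. Now $Q_a$ comes from $P_C$ by a substitution defined over $\mathbb E$. So each of its coefficients is a sum $\sum e_mo_m$, with $e_m\in\mathbb E$ and with $o_m\in\OO$ linearly independent over $k$. By linear disjointness of $K$ and $\overline{k(z')}$, the absolute value of this sum is $\max|e_m|$. Thus $|e_m|\leq\rho_a$.

Extend $v$ to $\overline{\mathbb F}$ and embed $\mathbb E$ isometrically in it over $k(x)$. This is possible because all extensions of a valuation to $\overline{k(x)}$ are conjugate. Since $|o_m|_v\leq1$, the coefficients of $Q_a$ are also bounded by $\rho_a$ for $|\cdot|_v$. The converse implication of Lemma \ref{roots} gives, for some $a$,
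\[
\langle\xi,dx\rangle=\tau_a+\sum_i\alpha_i\frac{dz_i}{z_i},\qquad|\alpha_i|_v\leq1 .
\]
This is an identity of forms over $k$. Therefore $\omega=\sum d\alpha_i\wedge dz_i/z_i$ is logarithmic at $v$.

\smallskip
\emph{(ii) implies (iii).} Let $\f$ be any frame adapted to $C$. Take a local parameter $s$ at a point $s_0$, and put $\delta=s\partial_s$. Since the fibers are Lagrangian, on the total space we have
\begin{equation}\label{omega}
\omega=\frac{ds}{s}\wedge\langle\delta\xi,dx\rangle,\qquad\delta x=0 .
\end{equation}
Condition (ii), for the valuations trivial on $k(T)$, thus says that the velocities are logarithmic. By Proposition \ref{const}, $C\in\B_\f(\sigma)(K)$ for some $\sigma$ defined over $k$.

Suppose that a coefficient of $P_C$ has a pole at $s_0$. Then some branch, expanded in fractional powers of $s$ over $\overline{k(x)}$, has a pole. So does $\delta\xi$. At the corresponding divisorial valuation, $ds/s$ and the $dx_i$ are a basis of the logarithmic forms, and \eqref{omega} contradicts (ii).

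Hence $P_C$ is regular at $s_0$. The equations $P_C(x,u,\langle\xi,u\rangle)=0$ show that the limit of $j_*C$ in $\PP^{2N}$ misses $\Lambda$. This limit has no component at infinity, so it is the closure of $j_*C_{s_0}$. It lies in $\B_\f(\sigma)$ by Lemma \ref{closed}.
\end{proof}

\subsection{End of the proof}
Any two points in a connected component of $\B_\f(\sigma)$ are joined by a chain of images of smooth curves. Along each curve, the polar part is constant in every frame adapted to the generic member, by Proposition \ref{paths}. By Lemma \ref{trace}, all the members have the same adapted frames. So the component lies in a single class.

A class which meets $\B_\f(\sigma)$ is contained in it, and is therefore a union of its connected components. Lemma \ref{closed} and Proposition \ref{const} now give (a). We also see that \emph{$\B_\f(\sigma)$ is a finite union of classes}.

By Proposition \ref{const}, the generic point of an irreducible subvariety of a logarithmic family lies in some $\B_\f(\sigma)$. So does a dense open subset of this subvariety, and (b) follows by noetherian induction.

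Finally, two cycles are in the same connected component of a class exactly when they are joined by a chain of families satisfying condition (ii) of Proposition \ref{paths}. This condition involves only $(T^*X,\omega)$, which proves (c). \qed

\begin{remark}\label{dim1}
When $X=\A^1$ and $j$ is the identity, every curve is Lagrangian, and \eqref{E} shows that a nonempty $\B_\f(\sigma)$ is an affine space. It is thus a single class, and we recover the families of \cite[\S3.4]{Ko}.
\end{remark}

\section{Proof of Theorem \ref{th2}}\label{sth2}
We write $\kappa=\overline{\mathbb F}_p$ and assume $M\neq0$ and $1/2\in R$. By Bitoun's theorem we may assume that all the $C_\varphi(M)$ are Lagrangian.

In a frame, $M'=j_+M$ is a holonomic module over the Weyl algebra, whose generators $(x_i,\partial_i)$ we choose according to the coordinates $(x,\xi)$. We have
\[
C_\varphi(M')=j_*C_\varphi(M).
\]
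Indeed, in \'etale coordinates where $X$ is defined by $x_{n+1}=\dots=x_N=0$, the direct image is $M_\varphi\otimes\kappa[\partial_{n+1},\dots,\partial_N]$. The second factor is killed by $x_{n+1}^p,\dots,x_N^p$ and is free of rank $p^{N-n}$ over $\kappa[\partial_{n+1}^p,\dots,\partial_N^p]$. Moreover $C_\varphi$ commutes with linear symplectic changes of coordinates, since for odd $p$ the $p$-th power is additive on the linear span of the generators.

\subsection{A frame adapted to all the reductions}
The choice of coordinates below is due to Bernstein. It was applied to $p$-supports by Etingof \cite{Et}.

\begin{lemma}\label{bern}
There is a frame which, for $R$ large enough, is adapted to every $C_\varphi(M)$.
\end{lemma}
\begin{proof}
Take a good filtration of $M'$ for the Bernstein filtration. The support of $\operatorname{gr}M'$ is a cone of dimension $N$. As in Section \ref{spolar}, in general coordinates it meets $\{x=0\}$ only at the origin. Then $\operatorname{gr}M'$ is finite over $k[x]$. So $M'$ has generators $m_1,\dots,m_l$ over $k[x]$, of degrees $d_1,\dots,d_l$, with
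\[
\partial_im_\alpha=\sum_\beta c_{i\alpha\beta}(x)\,m_\beta,\qquad\deg c_{i\alpha\beta}\leq1+d_\alpha-d_\beta .
\]
For $R$ large enough the same holds in $M'_\varphi$. There $\partial_i^p$ is $\kappa[x]$-linear, and acts on the generators by a matrix $b_i$ with $\deg b_{i\alpha\beta}\leq p+d_\alpha-d_\beta$. By the Cayley--Hamilton theorem, $\det(\xi_i^p-b_i(x))$ vanishes on $C_\varphi(M')$, where $\xi_i$ denotes the $i$-th coordinate. This polynomial has total degree $pl$ and is monic of degree $pl$ in $\xi_i$. Hence the closure of the cycle misses $\Lambda$.
\end{proof}

\subsection{Normal form at infinity}
Now take any frame. Let $E=k(x)\otimes_{k[x]}M'$, of dimension $r$, and write $\nabla_i$ for the action of $\partial_i$. We use the following standard form of the Levelt--Turrittin theorem.

\begin{lemma}\label{LT}
There are a finite extension $k'$ of $k(y)$, a root $t=x_1^{-1/e}$, elements $f_1,\dots,f_r\in t^{-1}k'[t^{-1}]$, called the irregular values, and a basis of $E\otimes k'((t))$ in which
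\begin{equation}\label{nf}
\nabla_i=\partial_i+\diag(\partial_if_1,\dots,\partial_if_r)+B_i,\qquad|B_i|\leq\eps .
\end{equation}
The matrix $G$ expressing this basis in a given basis of $E$ can be taken with entries in $k'[t,t^{-1}]$.
\end{lemma}
\begin{proof}
The theorem in one variable \cite{Le} gives $k'$, $t$, the $f_a$, and a basis in which $t\partial_t$ has the matrix $\diag(t\partial_tf_a)+\Omega_0$. Here $\Omega_0$ has entries in $k'$, is block diagonal for the partition by equal $f_a$, and no two of its eigenvalues differ by a nonzero integer.

Write the matrix of $\partial_{y_l}$ as $\diag(\partial_{y_l}f_a)+\Omega_l$. Integrability reads
\[
t\partial_t\Omega_l+[\diag(t\partial_tf_a)+\Omega_0,\Omega_l]=\partial_{y_l}\Omega_0 .
\]
The term of lowest order in an off-diagonal block shows that this block of $\Omega_l$ is zero. In the diagonal blocks, the coefficient of $t^m$ with $m\neq0$ is killed by the invertible operator $m+\operatorname{ad}\Omega_0$. So $\Omega_l$ does not depend on $t$. Since
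\begin{equation}\label{der}
\partial_1=-x_1^{-1}\Bigl(\frac te\,\partial_t+\sum_{l\geq2}y_l\partial_{y_l}\Bigr),\qquad\partial_l=x_1^{-1}\partial_{y_l}\quad(l\geq2),
\end{equation}
we obtain \eqref{nf}. This form is preserved by a change of basis $1+O(t^m)$ with $m$ large, so we may truncate $G$.
\end{proof}

We put $\sigma_a=(\partial_1f_a,\dots,\partial_Nf_a)$ and $\sigma_\f(M)=(\sigma_1,\dots,\sigma_r)$. These vectors have only exponents $>-1$.

\subsection{The determinant formula}
The next proposition is the main step. It extends the computation of Kontsevich in dimension one, and is related to \cite[\S2.2.3]{Mo}. As in Chambers's formula for clock and shift matrices \cite{Ch}, the extreme terms of a determinant of large size are not affected by non-commutativity.

\begin{proposition}\label{main}
Fix a frame $\f$. For $R$ large enough, whenever $\f$ is adapted to $C_\varphi(M)$, the cycle $j_*C_\varphi(M)$ has degree $r$ and satisfies the reduction of the equations \eqref{E} with $\sigma=\sigma_\f(M)$.
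\end{proposition}
\begin{proof}
We first reduce \eqref{nf} modulo $p$. For $R$ large enough, $1/e\in R$, and there is $g\in R[x]$ with an invertible coefficient such that $M'_R[1/g]$ is free of rank $r$ over $R[x,1/g]$. Choose a finitely generated \'etale $R[y]$-algebra $A\subset k'$, with $A\otimes_Rk\subset k'$, such that $1/g$, the $f_a$ and the entries of $G^{\pm1}$ lie in $A((t))$. This involves only finitely many elements of $k'$, because $G$ has been truncated. After localizing $R$, we may assume that $A$ is a free $R$-module.

The equations \eqref{E} express the vanishing of certain coefficients in $A$. Their reduction is the vanishing of the same coefficients in $A\otimes_\varphi\kappa$, with the numbers $\rho_a$ unchanged. This ring is reduced, so it suffices to work in the residue field $\kappa'$ at one of its generic points. The field $\kappa'$ is finite and separable over $\kappa(y)$.

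Let $F=\kappa'((t))\supset\kappa(x)$. The monomials in $t,y_2,\dots,y_N$ with exponents in $[0,p)$ are an orthogonal basis of $F$ over $F^p$, with $p^N$ elements. By \eqref{der}, each $\partial_i$ is an $F^p$-linear operator on $F$ of norm at most $\eps$. The derivation $\partial_i^p$ kills $x$, hence also $t$ and $y$, so it is zero.

The $\nabla_i$ are commuting $F^p$-linear operators on $F^r$, and the $\nabla_i^p$ are $F$-linear. Restriction of scalars along a purely inseparable extension of degree $p^N$ multiplies the multiplicities of joint eigenvalues by $p^N$. We apply this first to $\kappa(x)/\kappa(x^p)$. By the definition of $C=C_\varphi(M)$, it shows that $j_*C$ has $r$ branches $\xi_b$, and that the joint eigenvalues of $(\nabla_1^p,\dots,\nabla_N^p)$ over $F$ are their coordinatewise $p$-th powers.

Fix $a$. Jacobson's formula gives
\[
(\nabla_i-\partial_if_a)^p=\nabla_i^p-(\partial_if_a)^p-\partial_i^pf_a=\nabla_i^p-(\partial_if_a)^p .
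\]
The operators $\nabla_i-\partial_if_a$ commute. We restrict scalars from $F$ to $F^p$ and take $p$-th roots. Their joint eigenvalues are then the $\xi_b-\sigma_a$, each repeated $p^N$ times. Therefore
\begin{equation}\label{detf}
{\det}_{F^p}\Bigl(\mu-\sum_iu_i(\nabla_i-\partial_if_a)\Bigr)=P_C\bigl(x,u,\langle\sigma_a,u\rangle+\mu\bigr)^{p^N}.
\end{equation}

Write the operator on the left in the orthogonal basis $(e_\alpha)$ of $F^r$ formed by the above monomials in each copy of $F$. By \eqref{nf}, an entry in row $\beta$ and column $\alpha$ has norm at most
\[
\max(\eps,|\sigma_b-\sigma_a|)\,|e_\alpha|/|e_\beta|
\]
if $e_\beta$ belongs to the $b$-th copy. The ratios $|e_\alpha|/|e_\beta|$ cancel in each term of the determinant. Reduction does not increase $|\sigma_b-\sigma_a|$, so the determinant has norm at most $\rho_a^{p^N}$. With \eqref{detf}, this is \eqref{E}.
\end{proof}

\subsection{End of the proof}
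Take $\f$ as in Lemma \ref{bern}. By Proposition \ref{main}, every $C_\varphi(M)$ lies in the reduction of $\B_\f(\sigma_\f(M))$, which is a finite union of classes.

Let $\B$ be one of them, and suppose that its polar part in some adapted frame $\f'$ differs from $\sigma_{\f'}(M)$. Then $\f'$ is adapted to all the members of $\B$, and none of them satisfies the conclusion of Proposition \ref{main} for $\f'$. Both facts persist in every $\B_\varphi$ after enlarging $R$. So no $C_\varphi(M)$ lies in $\B_\varphi$, and we discard $\B$.

Two distinct classes have different polar parts in some common adapted frame, so at least one of them is discarded. After finitely many steps at most one class remains. One does remain, since homomorphisms $\varphi$ exist for every $R$. It has the announced polar parts. Uniqueness holds because disjoint classes have disjoint reductions for $R$ large enough. \qed

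\section{On smooth logarithmic families}\label{ssmooth}
We prove Theorem \ref{th3}. The curve $L=\{x^6\xi^2=x-1\}$ is isomorphic to $\PP^1\setminus\{\infty,\pm\sqrt{-1}\}$ through
\[
x=1+w^2,\qquad\xi=w/(1+w^2)^3,\qquad w=x^3\xi .
\]
So $\Omega_{\log}(L)$ has dimension $2$ and contains $\eta_0=dw/(1+w^2)$.

Suppose that $L$ is the fiber at $s_0$ of a smooth logarithmic family. Restrict the family to a smooth connected curve $T$ through $s_0$, with a local parameter $s$ such that $\partial_s$ gives $\eta_0$ at $s_0$. Put $\OO=\OO_{T,s_0}$ and $K=\overline{k(T)}$. The generic fiber $L_K$ is smooth, its velocities are logarithmic, and
\begin{equation}\label{two}
\dim\Omega_{\log}(L_K)=2,
\end{equation}
because these properties hold at all closed points of $T$.

\begin{lemma}\label{noescape}
Near $s_0$, the family is a morphism from $T$ to the class of $L$.
\end{lemma}
\begin{proof}
In this proof, $(x,\xi)$ are linear symplectic coordinates adapted to $L_K$. The polar part is defined over $k$ by Proposition \ref{const}. As in the proof of Proposition \ref{paths}, it suffices to show that the spectral polynomial is regular at $s_0$. If it is not, there is a divisorial valuation $v$ above $s_0$, trivial on $k(x)$, at which $\delta\xi$ has a pole. Here $\delta=s\partial_s$ and $\delta x=0$.

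After a finite base change, the smooth compactification of $L_K$ has a regular semistable model $\mathcal C$ over $\OO$ with the following properties \cite{DM}. The points at infinity extend to disjoint sections, whose sum we denote by $\Sigma$. The special fiber $\mathcal C_0$ has smooth components. One of them, $\Gamma$, is the compactification of $L$, and one of them, $\Gamma_v$, corresponds to $v$.

Let $\mathcal K$ be the relative dualizing sheaf. By \eqref{two}, $H=H^0(\mathcal C,\mathcal K(\Sigma))$ is free of rank $2$. Each connected component of $\mathcal C_0$ meets $\Sigma$, so $H^1$ vanishes and $H/sH=H^0(\mathcal C_0,\mathcal K(\Sigma))$.

We claim that each of the three points of $\Gamma\setminus L$ either lies on $\Sigma$, or is joined to $\Sigma$ by a chain of components other than $\Gamma$. A general linear function $h$ on $\A^2$ is regular at the generic point of $\Gamma$, and $h|_\Gamma$ has a pole at these three points. Such a point is therefore on $\Sigma$ or is a node. In the second case, let $W$ be the connected component of $\overline{\mathcal C_0\setminus\Gamma}$ through it.

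Suppose that $W$ misses $\Sigma$. Then near $W$ the polar divisor $Z$ of $h$ is nonzero and supported in $W$. The relation $Z\cdot\operatorname{div}h=0$ gives $Z^2\geq0$. But the intersection form is negative definite on $W$, which is a proper part of a connected fiber. This contradiction proves the claim.

Placing differentials of the third kind along these chains, we extend any element of $\Omega_{\log}(L)$ to a section of $\mathcal K(\Sigma)$ on $\mathcal C_0$. So the restriction of $H/sH$ to $\Gamma$ has rank at least $2$, and is injective. Consequently, an element of $H[1/s]$ without a pole along $\Gamma$ belongs to $H$.

This applies to $\eta_\delta=\delta\xi\,dx$, because the original family is smooth along $L$. Finally $dx$ generates $\mathcal K$ at the generic point of $\Gamma_v$, on which $x$ is nonconstant. So $\delta\xi$ has no pole at $v$, a contradiction.
\end{proof}

We now use the frame $(x',\xi)$ with $x'=x+\xi$, which is adapted to $L$. Its eight branches are
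\[
\xi_{1,2}=\pm x'^{-5/2}+\cdots,\qquad\xi=x'-\zeta x'^{-1/3}+\cdots\quad(\zeta^6=-1).
\]
By Lemma \ref{noescape}, $L_K$ has the same polar part, and its spectral polynomial has coefficients in $\OO$. Hensel's lemma separates the two small branches from the six others. Hence
\[
\Delta=(\xi_1-\xi_2)^2\in\OO((1/x')).
\]
Let $d$ be the degree of $\Delta$ in $x'$. The discriminant of $L_K$ over the $x'$-line has degree $d+24-10$. Here $24$ comes from the ordered pairs formed by a small and a large branch, and $-10$ from the $30$ ordered pairs of large branches. Since $L_K$ is smooth, the Riemann--Hurwitz formula gives
\[
\chi(L_K)=8-(d+14).
\]

Let $m$ be the number of points at infinity of $L_K$. The polar parts of the large branches form two orbits under monodromy, so $m\geq3$. Thus \eqref{two} yields
\[
4=2\dim\Omega_{\log}(L_K)=m-\chi(L_K)\geq9+d .
\]
So $d\leq-5$, and $\partial_s\Delta$ also has degree at most $-5$.

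On the other hand, at $s_0$ the form $\partial_s\xi_a\,dx'$ equals $\eta_0$ on the branch $\xi_a$. This gives $\partial_s\xi_{1,2}=\pm\frac12x'^{-3/2}+\cdots$. Therefore, at $s_0$,
\[
\partial_s\Delta=2(\xi_1-\xi_2)(\partial_s\xi_1-\partial_s\xi_2)=4x'^{-4}+\cdots .
\]
This contradiction proves Theorem \ref{th3}. \qed

\section{Conclusion}
The truncated expansions at infinity divide the Lagrangian cycles of $T^*X$ into finite dimensional logarithmic families. The reductions of a holonomic module all lie in one of them, which can be read from its irregular values in characteristic zero. This settles prediction (A), while Theorem \ref{th3} refutes (B).

Two questions remain. We do not know whether the classes are connected when $n>1$. If they are, they are invariant under all symplectomorphisms, by Theorem \ref{th1}(c). Also, our counterexample has two branches with the same polar part. It would be interesting to find a separation condition at infinity under which (B) holds in every dimension.

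\end{document}
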